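\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,thmtools,thm-restate,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Definition,sibling=theorem]{definition}
\declaretheorem[name=Claim,sibling=theorem]{claim}

\let\le\leqslant
\let\ge\geqslant
\newcommand{\M}{\mathcal{M}}

\title{Embracing exchange sequences and polyhedron diameter below the Kalai--Kleitman bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the embracing exchange distance in an oriented matroid of rank $r$ is at most $r^{O(\sqrt{\log r})}$. The previous bound, due to B\'erczi, Knauer, Montejano, and N\'ador, is $2r^{\log_2(r)+3}$. As a consequence, a $d$-dimensional polyhedron with $n$ facets has diameter at most $(n-d)^{O(\sqrt{\log d})}$, whereas the exponent in the Kalai--Kleitman bound and its refinements is of order $\log d$. We also reduce, asymptotically by half, the factor lost when a path in an oriented matroid polyhedron is lifted to an exchange sequence.
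\end{abstract}

\section{Introduction}

How many vertex exchanges are needed to turn one simplex containing the origin into another, if the origin must stay inside throughout? This question of Caoduro, Khodamoradi, Paat, and Shepherd was carried over to oriented matroids by B\'erczi and N\'ador~\cite{BN25}. We follow the conventions of~\cite{BKMN26}. Fix an oriented matroid $\M$ of rank $r$ and an element $e$. If $B$ is a basis avoiding $e$, write $C(B,e)$ for the signed circuit in $B\cup\{e\}$ that is positive on $e$, and call $B$ \emph{$e$-embracing} if this circuit has no negative element. Join two $e$-embracing bases by an edge when they differ by a single exchange. The distance in the resulting graph is the \emph{$e$-embracing distance} $d_e$. Throughout, $\log$ has base $2$.

It was conjectured in~\cite{BN25} that $d_e\le r$. B\'erczi, Knauer, Montejano, and N\'ador~\cite{BKMN26} compared $d_e$ with the distance in the graph $G(P_{\M^*,e})$ of the oriented matroid polyhedron whose vertices are the positive circuits through $e$. Their main theorem~\cite[Theorem~1.3]{BKMN26} states that if $C(B,e)$ and $C(B',e)$ are at distance $\ell\ge1$ in this graph, then
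\begin{equation}\label{eq:old}
\ell\le d_e(B,B')\le r\ell .
\end{equation}
They used the first inequality to refute the conjecture. From the second one and the argument of Kalai and Kleitman~\cite{KK92} they derived $d_e(B,B')\le 2r^{\log r+3}$. Our main result lowers the order of this exponent from $\log r$ to $\sqrt{\log r}$:

\begin{restatable}{theorem}{main}\label{thm:main}
Let $\M$ be an oriented matroid of rank $r\ge2$, let $B,B'$ be $e$-embracing bases of $\M$, and put $m=|B\setminus B'|$. Then
\[
d_e(B,B')\le r^{\,c\sqrt{\log(2+m/\log r)}},
\]
where $c$ is an absolute constant. In particular, $d_e(B,B')\le r^{O(\sqrt{\log r})}$.
\end{restatable}

The first inequality in~\eqref{eq:old} turns this into a diameter bound, which improves on the known ones already for convex polytopes:

\begin{restatable}{corollary}{poly}\label{cor:poly}
Let $d\ge2$ and $n\ge d+2$. The graph of a pointed $d$-dimensional polyhedron with $n$ facets has diameter at most
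\[
(n-d)^{\,c\sqrt{\log(2+d/\log(n-d))}}\le(n-d)^{O(\sqrt{\log d})}.
\]
The same bound holds for $G(P_{\M^*,e})$ whenever $\M^*$ is an oriented matroid of rank $d+1$ on $n+1$ elements.
\end{restatable}

Both results come from a statement about set systems. A \emph{complex} on a finite set $V$ is a nonempty family of subsets of $V$, its \emph{faces}, that is closed under taking subsets. A sequence $(K_1,\dots,K_L)$ of complexes is \emph{convex} if $K_a\cap K_{a''}\subseteq K_{a'}$ for all $a<a'<a''$. This is a form of the connected layer families of Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss~\cite{EHRR10}, which were also the subject of the Polymath~3 project; see~\cite{San13}.

\begin{restatable}{theorem}{convex}\label{thm:convex}
Let $(K_1,\dots,K_L)$ be a convex sequence of complexes on a set of size $n\ge2$, all of whose faces have at most $d\le n$ elements. If no two consecutive terms have a maximal face in common, then
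\[
L\le n^{\,c_0\sqrt{\log(2+d/\log n)}},
\]
where $c_0$ is an absolute constant.
\end{restatable}

Finally, a closer count in the lifting procedure of~\cite{BKMN26} improves the second inequality in~\eqref{eq:old} for all $r,\ell\ge3$:

\begin{restatable}{theorem}{lift}\label{thm:lift}
Let $\M$ be an oriented matroid of rank $r$, let $B,B'$ be $e$-embracing bases of $\M$, and let $\ell$ be the distance of $C(B,e)$ and $C(B',e)$ in $G(P_{\M^*,e})$. Then $d_e(B,B')\le (r+1)\lfloor \ell/2\rfloor+r$.
\end{restatable}

One would like to know the optimal exponent in Theorem~\ref{thm:main}. According to~\cite{CW26}, OpenAI has announced polytopes whose diameter is superpolynomial in the number of facets. Granting this result, which we do not use, \eqref{eq:old} shows that the exponent cannot be bounded. We have not been able to decide whether $\sqrt{\log r}$ is its true order, nor whether Theorem~\ref{thm:convex} is tight. Our constants are large, and we have not tried to optimize them.

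\paragraph{Relation to previous work.}
The Kalai--Kleitman bound for polyhedra is $n^{\log d+2}$. Todd~\cite{Tod14} improved it to $(n-d)^{\log d}$ and Sukegawa~\cite{Suk19} to $(n-d)^{\log O(d/\log d)}$. The best general bounds we know of are $(n-d)^{\log O(d/\log^2d)}$ and $(n-d)^{\frac12\log(n-d)+O(1)}$, both due to Liu, Ge, and Ye~\cite{LGY26}. For layered families of $d$-subsets of an $n$-set, Benedetti and Menara~\cite{BM26} bound the number of layers by $(n-d+1)\binom{\lfloor\log(n-d+1)\rfloor+d-1}{d-1}$. All of these rest on the Kalai--Kleitman recurrence, and for $n=2d$ all are of the form $2^{\Theta(\log^2d)}$. In that case our bounds are $2^{O(\log^{3/2}d)}$.

From~\cite{KK92,EHRR10} we take the layering by distance and the following step: a face that occurs near both ends of a convex sequence occurs everywhere in between, so one may shorten the sequence slightly and pass to the link of that face. In those papers the face is a single vertex, and up to $d$ steps are spent on each halving of the number of vertices. We use faces of many sizes, and we measure a complex by the fraction of a random sample that a few of its faces can cover, for about $\sqrt{\log d}$ sample sizes at once. A weighted sum of these measures then contracts by a constant factor, up to a small additive error, after only $2^{O(\sqrt{\log d})}$ steps. Testing a set system on a random sample is familiar from work on sunflowers~\cite{ALWZ21}, although we need no result from there.

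\section{Convex sequences}

The aim of this section is to prove Theorem~\ref{thm:convex}. The only external tool is the bounded differences inequality~\cite{McD89}: if $Y$ is a function of $W$ independent random variables and changing one of them changes $Y$ by at most $1$, then
\begin{equation}\label{eq:mcd}
\Pr[Y\le \mathbb{E}Y-\delta W]\le\exp(-2\delta^2W)\qquad\text{for all }\delta>0 .
\end{equation}

A \emph{vertex} of a complex $K$ is an element $v$ with $\{v\}\in K$. The \emph{link} of a face $S$ is the subcomplex $K/S=\{T\mid T\cap S=\emptyset,\ T\cup S\in K\}$. The \emph{union} of a convex sequence $(K_1,\dots,K_L)$ is the complex $K_1\cup\dots\cup K_L$. A \emph{minor} of the sequence is a sequence $(K_a/S)_{a\in J}$, where $J\subseteq[L]$ is a nonempty interval and $S\in K_a$ for all $a\in J$. Minors are convex, a minor of a minor is a minor, and passing to a minor replaces the union by a subcomplex of it.

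For the next definition and three lemmas we fix a nonempty finite set $V$. All complexes are on $V$, but not every element of $V$ has to be a vertex.

\begin{definition}\label{def:sigma}
Let $K$ be a complex, let $w,k$ be positive integers, and let $x\in V^w$. A set $P\subseteq[w]$ is a \emph{$K$-set of $x$} if the entries $x_p$, $p\in P$, are distinct and form a face of $K$. Let $u_k(K,x)$ be the largest size of a union of $k$ (possibly empty or equal) $K$-sets of $x$, and put
\[
\sigma_{w,k}(K)=\frac1w\,\mathbb{E}\,u_k(K,x),
\]
where $x$ is uniformly distributed in $V^w$.
\end{definition}

Subsets of $K$-sets are $K$-sets. In particular, changing one entry of $x$ changes $u_k(K,x)$ by at most $1$.

\begin{lemma}\label{lem:basic}
Let $K,A,A'$ be complexes. Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\sigma_{w,k}(K)$ lies in $[0,1]$ and is nondecreasing in $k$ and in $K$.\label{it:mono}
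\item The number of vertices of $K$ is $\sigma_{1,k}(K)\,|V|$.\label{it:one}
\item If the faces of $K$ have at most $D$ elements, then $\sigma_{w,k}(K)\le kD/w$.\label{it:top}
\item $\sigma_{w,k}(A)+\sigma_{w,k}(A')\le\sigma_{w,2k}(A\cup A')+\sigma_{w,k^2}(A\cap A')$.\label{it:split}
\end{enumerate}
\end{lemma}

\begin{proof}
The first three assertions are immediate from the definition. For~\ref{it:split}, fix $x$, let $U=P_1\cup\dots\cup P_k$ be a union of $A$-sets of $x$, and let $U'=P'_1\cup\dots\cup P'_k$ be a union of $A'$-sets of $x$. Then $U\cup U'$ is a union of $2k$ sets that are $(A\cup A')$-sets, and $U\cap U'$ is the union of the $k^2$ sets $P_i\cap P'_j$, which are $(A\cap A')$-sets. Now use $|U|+|U'|=|U\cup U'|+|U\cap U'|$ and take expectations.
\end{proof}

We will apply~\ref{it:split} to complexes coming from the two ends of a convex sequence, so we need to control its last term. The next lemma compares that term with the measure of the whole union on a sample $q$ times larger. As long as the term is too large, we can pass to a link and make progress. The point is that the number of such steps has a bound independent of $w$, of $|V|$, and of the size of the faces.

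\begin{lemma}\label{lem:progress}
Let $0<\delta<1$ and let $w,q,k$ be positive integers with
\begin{equation}\label{eq:hyp}
\delta^2q\ge2\qquad\text{and}\qquad \delta^2k\ge\ln(6qk^2/\delta).
\end{equation}
For every complex $K$ there is a function $\pi\colon K\to\{0,1,\dots,\lfloor qk/\delta\rfloor\}$, nondecreasing under inclusion, with the following property. If $S\in K$ and $\Lambda\subseteq K/S$ is a complex with
\[
\sigma_{w,k^2}(\Lambda)\ge 2\sigma_{qw,k}(K)+3\delta,
\]
then $\pi(S\cup T)>\pi(S)$ for some $T\in\Lambda$.
\end{lemma}

\begin{proof}
Put $W=qw$, $s=\sigma_{W,k}(K)$, and $b=\lceil\delta w/k^2\rceil$. Then $1\le b\le w$ and $W/b\le qk^2/\delta$. Also, \eqref{eq:hyp} gives $1/k\le\delta$. All probabilities refer to the uniform distribution on $V^W$.

For $S\in K$ and an integer $j\ge0$, let $\mathcal{E}(S,j)$ be the set of those $x\in V^W$ that have a \emph{witness}, by which we mean a set $Z\subseteq[W]$ such that
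\begin{itemize}
\item $|Z|\le 2sW+jb$, and
\item every $(K/S)$-set of $x$ disjoint from $Z$ has at most $W/k-jb$ elements.
\end{itemize}
Say that $S$ \emph{attains} $j$ if
\[
\Pr[\mathcal{E}(S,j)]\ge p_j,\qquad\text{where}\quad p_j=\frac12\left(2\binom Wb\right)^{-j}.
\]
For faces $S\subseteq S'$ we have $K/S'\subseteq K/S$, so $S'$ attains every value that $S$ attains.

\begin{claim}\label{cl:range}
Every face of $K$ attains $0$. If some face attains $j$, then
\[
jb\le W/k,\qquad j\le qk/\delta,\qquad\text{and}\qquad p_j\ge2\exp(-2\delta^2W).
\]
\end{claim}

\begin{proof}
By Markov's inequality, $u_k(K,x)\le2sW$ with probability at least $1/2$. For such an $x$, take $K$-sets $P_1,\dots,P_k$ whose union $Z$ has size $u_k(K,x)$. We may take them pairwise disjoint, so the smallest has at most $W/k$ elements. A larger $K$-set disjoint from $Z$ could replace it and would increase the union. Hence $Z$ is a witness for $x\in\mathcal{E}(\emptyset,0)$. Thus $\emptyset$, and therefore every face, attains $0$.

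If $S$ attains $j$, then $\mathcal{E}(S,j)$ is nonempty. Since the empty set is a $(K/S)$-set disjoint from any witness, we get $jb\le W/k$, and so $j\le W/(kb)\le qk/\delta$. Using $\binom Wb\le(3W/b)^b$ and~\eqref{eq:hyp}, we obtain
\[
2p_j\ge(6W/b)^{-jb}\ge(6qk^2/\delta)^{-W/k}\ge\exp(-\delta^2W)\ge4\exp(-2\delta^2W),
\]
where the last step uses $\delta^2W\ge2$.
\end{proof}

Define $\pi(S)$ as the largest value attained by $S$. This function is nondecreasing, and by Claim~\ref{cl:range} it has the required range. Now let $S$ and $\Lambda$ be as in the statement, and put $j=\pi(S)$.

\begin{claim}\label{cl:common}
There is a set $P\subseteq[W]$ of size $b$ such that the following event $\mathcal{G}$ has probability at least $p_{j+1}$: the set $P$ is a $\Lambda$-set of $x$, and $x$ belongs to $\mathcal{E}(S,j)$ with a witness disjoint from $P$.
\end{claim}

\begin{proof}
Cut $x\in V^W$ into $q$ consecutive blocks $x^1,\dots,x^q\in V^w$, and let $Y=\sum_{i=1}^q u_{k^2}(\Lambda,x^i)$. Then $\mathbb{E}Y=W\sigma_{w,k^2}(\Lambda)\ge(2s+3\delta)W$, and changing one entry of $x$ changes $Y$ by at most $1$. By~\eqref{eq:mcd} and Claim~\ref{cl:range},
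\[
\Pr[Y\le(2s+2\delta)W]\le\exp(-2\delta^2W)\le p_j/2 .
\]
So with probability at least $p_j/2$ we have both $x\in\mathcal{E}(S,j)$ and $Y>(2s+2\delta)W$.

Consider such an $x$ and a witness $Z$ for it. Then $|Z|\le2sW+W/k\le(2s+\delta)W$. By the definition of $Y$, there is a collection of $qk^2$ sets, each a $\Lambda$-set of $x$, that covers $Y$ positions. At least $\delta W$ of these lie outside $Z$. One of the sets therefore has at least $\delta W/(qk^2)=\delta w/k^2$ positions outside $Z$, and so $x$ has a $\Lambda$-set of size exactly $b$ disjoint from $Z$. There are $\binom Wb$ candidates for this set. Hence one of them works with probability at least $p_j/\bigl(2\binom Wb\bigr)=p_{j+1}$.
\end{proof}

By averaging over the entries in $P$, there is $y\in V^P$ with $\Pr[\,\mathcal{G}\mid x|_P=y\,]\ge p_{j+1}$. As this probability is positive, the entries of $y$ are distinct and form a face $T\in\Lambda$. In particular $T\cap S=\emptyset$ and $S\cup T\in K$. We show that $S\cup T$ attains $j+1$.

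Let $z\in V^W$ be uniform, and let $x$ arise from $z$ by overwriting the entries in $P$ with $y$. With probability at least $p_{j+1}$ we have $x\in\mathcal{G}$. In that case let $Z$ be a witness for $x\in\mathcal{E}(S,j)$ disjoint from $P$. Then $|Z\cup P|\le2sW+(j+1)b$. Let $Q$ be a $(K/(S\cup T))$-set of $z$ disjoint from $Z\cup P$. The entries of $x$ and $z$ agree on $Q$, they are distinct, they avoid $S\cup T$, and together with $S\cup T$ they form a face of $K$. Hence $Q\cup P$ is a $(K/S)$-set of $x$ disjoint from $Z$, which gives $|Q|\le W/k-(j+1)b$. Thus $Z\cup P$ is a witness for $z\in\mathcal{E}(S\cup T,j+1)$. It follows that $\pi(S\cup T)\ge j+1$.
\end{proof}

We now use Lemma~\ref{lem:progress} for several sample sizes simultaneously. Given an integer $t\ge2$, put
\[
\delta=2^{-5t},\qquad q=2^{30t},\qquad\text{and}\qquad \Phi_k(K)=\sum_{i=0}^{t}4^i\,\sigma_{q^i,k}(K).
\]

\begin{lemma}\label{lem:round}
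Let $t\ge2$, $h\ge1$, and $k$ be integers with $2^{14t}\le k\le2^{24t}$. Let $(K_1,\dots,K_L)$ be a convex sequence of length $L=2^{61t}h$ with union $K$. Then at least one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item Some set with at least $2^{t^2}$ elements is a face of $L/2$ consecutive terms.\label{it:big}
\item Some minor of length $h$ has a union $A$ with $\Phi_k(A)\le\frac34\Phi_{2k}(K)+2^{-3t}$.\label{it:drop}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that~\ref{it:big} fails. The conditions~\eqref{eq:hyp} hold, because $\delta^2q=2^{20t}$ and
\[
\ln(6qk^2/\delta)\le3+83t\le2^{4t}\le\delta^2k .
\]
For $0\le i<t$, let $\pi_i$ be the function that Lemma~\ref{lem:progress} gives for $K$ and $w=q^i$. Their sum $\Pi$ is nondecreasing under inclusion. Since $qk/\delta\le2^{59t}$, its values are integers between $0$ and $N=t\,2^{59t}$. Since $8t\le 4^t$, we have $L\ge4(N+1)h$.

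For $0\le j\le N+1$, let $J_j=\{jh+1,\dots,L-jh\}$. Each of these intervals has at least $L/2$ elements. We construct faces $\emptyset=S_0\subseteq S_1\subseteq\cdots$ of $K$ such that
\[
\Pi(S_j)\ge j\qquad\text{and}\qquad S_j\in K_a\quad\text{for all }a\in J_j .
\]
Suppose that $S_j$ has been constructed, so that $j\le N$. Let $A$ be the union of the links $K_a/S_j$ over the first $h$ indices $a\in J_j$, and let $A'$ be their union over the last $h$ indices. Both are unions of minors of length $h$, and both are subcomplexes of $K/S_j$. By convexity,
\begin{equation}\label{eq:middle}
S_j\cup T\in K_a\qquad\text{for all }T\in A\cap A'\text{ and }a\in J_{j+1}.
\end{equation}
We stop if
\begin{equation}\label{eq:stop}
\sigma_{q^i,k^2}(A\cap A')\le2\sigma_{q^{i+1},k}(K)+3\delta\qquad\text{for all }0\le i<t .
\end{equation}
Otherwise Lemma~\ref{lem:progress}, with $\Lambda=A\cap A'$, gives $T\in A\cap A'$ with $\pi_i(S_j\cup T)>\pi_i(S_j)$ for some $i$. No other summand of $\Pi$ decreases, so by~\eqref{eq:middle} we may take $S_{j+1}=S_j\cup T$.

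As $\Pi\le N$, the construction stops. Consider $A$ and $A'$ at that moment. By~\eqref{eq:middle} and the failure of~\ref{it:big}, every face of $A\cap A'$ has fewer than $2^{t^2}$ elements. Hence Lemma~\ref{lem:basic}\ref{it:top} and $t\ge2$ give
\[
\sigma_{q^t,k^2}(A\cap A')\le2^{48t+t^2-30t^2}\le\delta .
\]
Together with~\eqref{eq:stop}, this yields
\[
\Phi_{k^2}(A\cap A')\le\sum_{i=0}^{t-1}4^i\bigl(2\sigma_{q^{i+1},k}(K)+3\delta\bigr)+4^t\delta\le\tfrac12\Phi_k(K)+2\cdot4^t\delta .
\]
By Lemma~\ref{lem:basic}\ref{it:mono} and~\ref{it:split},
\[
\Phi_k(A)+\Phi_k(A')\le\Phi_{2k}(K)+\Phi_{k^2}(A\cap A')\le\tfrac32\Phi_{2k}(K)+2\cdot2^{-3t}.
\]
So $A$ or $A'$ satisfies~\ref{it:drop}.
\end{proof}

It remains to iterate Lemma~\ref{lem:round}.

\convex*

\begin{proof}
Put $\rho=\log(2+d/\log n)$ and $t=\lfloor\sqrt\rho\rfloor+1\ge2$, and let
\[
\nu=\lfloor(\log n)/t\rfloor+1,\qquad \lambda=1+\lfloor d/2^{t^2}\rfloor+610\,t^2\nu .
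\]
Suppose for a contradiction that $L\ge2^\lambda$. Discarding terms, we may assume $L=2^\lambda$. We pass to smaller and smaller minors, in at most $\nu$ stages, and we stop as soon as a stage would begin with a union that has no vertices.

At the beginning of a stage, let $V$ be the vertex set of the current union. We use this $V$ in Definition~\ref{def:sigma} during the whole stage. Put $k_j=2^{24t-j}$. The stage consists of rounds $j=1,\dots,10t$, and in round $j$ we apply Lemma~\ref{lem:round} with $k=k_j$. If~\ref{it:big} holds, we pass to the links of that face in those consecutive terms and apply the lemma again. Otherwise we pass to the minor in~\ref{it:drop}, and the round ends.

A step of the first kind halves the length and lowers the maximum size of a face by at least $2^{t^2}$. So there are at most $\lfloor d/2^{t^2}\rfloor$ such steps in all stages together. A step of the second kind divides the length by $2^{61t}$, and there are at most $10t\nu$ of them. By the choice of $\lambda$, the length is divisible by $2^{61t}$ whenever the lemma is applied, and the final minor has length at least $2$.

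Consider one stage. Let $\varphi_0$ be the value of $\Phi_{k_0}$ on the union at its beginning, and let $\varphi_j$ be the value of $\Phi_{k_j}$ on the union after round $j$. Steps of the first kind only shrink the union, so $\varphi_j\le\frac34\varphi_{j-1}+2^{-3t}$. From $\varphi_0\le\frac43\,4^t$ and $(3/4)^5<1/4$ we get
\[
\varphi_{10t}\le2^{-4t}\cdot\tfrac43\,4^t+4\cdot2^{-3t}<2^{-t}.
\]
By Lemma~\ref{lem:basic}\ref{it:one}, the union has fewer than $2^{-t}|V|$ vertices at the end of the stage.

Since $2^{-t\nu}n<1$, we end with a minor $(K_a/S)_{a\in J}$ of the original sequence that has no vertices and satisfies $|J|\ge2$. Then $S$ is a maximal face of $K_a$ for every $a\in J$, contrary to the hypothesis.

Therefore $L<2^\lambda$. Finally, $2^{t^2}\ge2^\rho\ge d/\log n$, $t\le2\sqrt\rho$, and $t^2\le4\rho\le8\log n$. Hence
\[
\lambda\le1+\log n+610\,t\log n+610\,t^2\le6200\sqrt\rho\,\log n,
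\]
and we may take $c_0=6200$.
\end{proof}

\section{Oriented matroids and polyhedra}

Our reference for oriented matroids is~\cite{BLSWZ99}. We need two standard facts about $G(P_{\M^*,e})$; see also~\cite[Section~2]{BKMN26}. First, this graph is connected. Second, if two circuits are adjacent in it, then the union $U$ of their supports has nullity two in $\M$, that is, $|U|-\operatorname{rk}(U)=2$. Indeed, the edge between them is a covector of $\M^*$ whose zero set, the complement of $U$, is a flat of corank two.

We begin with the lifting of paths. The exchanges below are those of~\cite{BKMN26}. What is new is that their cost is estimated two edges at a time.

\lift*

\begin{proof}
Take a shortest path from $C(B,e)$ to $C(B',e)$, and let $Y_0,\dots,Y_\ell$ be the supports of its circuits with $e$ removed. Every basis containing some $Y_i$ is $e$-embracing. Ordinary basis exchange leads from a basis $D$ to a basis $D'$ in $|D'\setminus D|$ steps without removing a common element. Therefore
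\begin{equation}\label{eq:same}
d_e(D,D')\le|D'\setminus D|\le r-|Y_i|\qquad\text{for all bases }D,D'\supseteq Y_i .
\end{equation}

Fix $i\in[\ell]$, put $a_i=|Y_i\setminus Y_{i-1}|$ and $U=Y_{i-1}\cup Y_i\cup\{e\}$, and choose $f\in Y_i\setminus Y_{i-1}$ and $g\in Y_{i-1}\setminus Y_i$. Since $f$ lies on a circuit in $U$, the set $U\setminus\{f\}$ has nullity one. Its only circuit is thus $Y_{i-1}\cup\{e\}$, and $U\setminus\{e,f\}$ is a basis of $U$. In the same way, $U\setminus\{e,g\}$ is a basis of $U$. In particular, $|Y_{i-1}\cup Y_i|\le r+1$.

Given a basis $D\supseteq Y_{i-1}$, extend $U\setminus\{e,f\}$ by elements of $D$ to a basis $D'$. Then $D'\supseteq Y_{i-1}$ and $|D'\setminus D|\le a_i-1$. Exchanging $g$ for $f$ in $D'$ replaces one basis of $U$ by another, and so it produces a basis containing $Y_i$. By~\eqref{eq:same}, this basis is at distance at most $a_i$ from $D$. Doing this for $i=1,\dots,\ell$, starting from $B$, and then using~\eqref{eq:same} once more, we obtain
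\[
d_e(B,B')\le a_1+\dots+a_\ell+r-|Y_\ell| .
\]
For every even $i\le\ell$ we have $a_{i-1}+a_i\le|Y_{i-1}|+a_i=|Y_{i-1}\cup Y_i|\le r+1$. If $\ell$ is odd, the remaining term satisfies $a_\ell\le|Y_\ell|$. The bound follows.
\end{proof}

In particular, as already shown in~\cite{BKMN26}, the exchange graph of the $e$-embracing bases of any oriented matroid is connected. This is all that the main theorem needs from the theory.

\main*

\begin{proof}
Put $V=B\cup B'$ and $n=|V|=r+m$. Let $H$ be the exchange graph of the $e$-embracing bases contained in $V$. For $S\subseteq V$, the bases in $H$ that avoid $S$, if there are any, are exactly the $e$-embracing bases of the restriction of $\M$ to $(V\setminus S)\cup\{e\}$. Hence they induce a connected subgraph of $H$.

Let $L$ be the distance of $B$ and $B'$ in $H$, so that $d_e(B,B')\le L$. For $0\le a\le L$, let $K_a$ consist of the sets $S\subseteq V$ that avoid some basis at distance exactly $a$ from $B$ in $H$. If $S\in K_a\cap K_{a''}$, then a path of bases avoiding $S$ leads from distance $a$ to distance $a''$, and it meets every distance in between. Thus $(K_0,\dots,K_L)$ is a convex sequence of complexes. The maximal faces of $K_a$ are the sets $V\setminus D$ with $D$ at distance $a$ from $B$. They have $m$ elements, and none of them is a maximal face of another term. Since $r\le n\le2r\le r^2$, Theorem~\ref{thm:convex} gives
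\[
L\le n^{\,c_0\sqrt{\log(2+m/\log n)}}\le r^{\,2c_0\sqrt{\log(2+m/\log r)}} .
\]
So we may take $c=2c_0$. The last assertion follows from $2+m/\log r\le2+r\le r^2$.
\end{proof}

\poly*

\begin{proof}
Let $\M^*$ have rank $d+1$ and $n+1$ elements. Then $\M$ has rank $r=n-d$. For a positive circuit $X$ through $e$, the support of $X$ without $e$ extends to a basis $B$, and $C(B,e)=X$. Any two bases $B,B'$ avoiding $e$ satisfy $|B\setminus B'|\le n-r=d$. The bound for $G(P_{\M^*,e})$ now follows from Theorem~\ref{thm:main} and the first inequality in~\eqref{eq:old}.

By means of its slack variables, a pointed $d$-dimensional polyhedron with $n$ facets is affinely isomorphic to $\{x\in\mathbb{R}^n\mid Ax=b,\ x\ge0\}$ for a matrix $A$ of rank $n-d$. Its graph is $G(P_{\M^*,e})$, where $\M$ is the oriented matroid of the columns of $A$ together with $e=-b$. So the same bound applies.
\end{proof}

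\end{document}
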